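# Global stability and scattering for the Maxwell–Born–Infeld system without weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the trivial solution of the Maxwell–Born–Infeld system on $\mathbb R^{1+3}$ is globally stable in the unweighted space $H^s$, for every $s>5/2$. Solutions stay small, and scatter, in the norm of the data. The result extends to data of infinite energy, and to large data whose linear evolution is small along causal curves. Every solution that scatters in $H^s$ is itself stable. The main tool is an $L^2$ trace estimate for free waves, uniform over all causal curves, which replaces the false endpoint Strichartz estimate.

## 1. Introduction

In the variables $u=(D,B)$, the Maxwell–Born–Infeld (MBI) system is [13, §6]

$$
\partial_tD=\operatorname{curl}\partial_Bh,\qquad \partial_tB=-\operatorname{curl}\partial_Dh,\qquad \operatorname{div}D=\operatorname{div}B=0,\tag{1}
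$$

where $h=\sqrt{1+|D|^2+|B|^2+|D\times B|^2}$.

### Previous results

Speck [13] proved global existence, with the decay rates of linear Maxwell theory, when $\sum_{k\le3}\|\langle x\rangle^{1+k}\nabla^ku(0)\|_{L^2}$ is small. Weighted results are also known with coupling to gravity [14] and on Schwarzschild spacetime [12]. Anjolras [2] proved stability of all constant states under perturbations $f$ with $\|f\|_{H^m}+\|\langle x\rangle^2f\|_{H^6}$ small, for large $m$.

The weakest localization assumption I know of for comparable equations is due to Gao, Li and Yin [8]. For cubic quasilinear wave systems in three dimensions, they prove global existence with a weight $\langle x\rangle^\mu$, $\mu>0$, on five derivatives of the data. For data of size $\varepsilon$ in $H^5\times H^4$ and derivative nonlinearities, they obtain the lifespan $\exp(c\varepsilon^{-2})$. They state that global existence for small data in $H^{s+1}\times H^s$, $s>5/2$, is unknown. Zhang and Zhou [17] treat equations with the null condition at classical regularity, but assume that angular derivatives are small.

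The obstruction to removing all weights is the failure of the $L^2_tL^\infty_x$ Strichartz estimate [10], even at a fixed frequency (see [15]).

### New results

Fix $s>5/2$ and $0\le\sigma<1$. Let $X$ be the space of divergence-free pairs $f=(D,B)$ with $\hat f\in L^1_{\rm loc}$ and

$$
\|f\|_X=\||\nabla|^\sigma f\|_{L^2}+\||\nabla|^sf\|_{L^2}<\infty .
$$

For $\sigma=0$ this is the $H^s$ norm. Let $U(t)$ be the linear Maxwell group.

**Theorem 1.** There are $\varepsilon_0,C>0$ such that each $f\in X$ with $\|f\|_X\le\varepsilon_0$ launches a unique global solution $u\in C(\mathbb R;X)$ of (1). It satisfies

$$
\sup_t\|u(t)\|_X\le C\|f\|_X,\qquad \lim_{t\to\pm\infty}\|u(t)-U(t)f_\pm\|_X=0
$$

for some $f_\pm\in X$. Every sufficiently small $f_+\in X$ arises in this way.

The case $\sigma=0$, $s=3$ removes every weight from Speck's hypothesis. For $\sigma>0$ the energy may be infinite. For example, by Sobolev embedding the theorem covers all divergence-free data with $|\nabla^kf|\le\varepsilon\langle x\rangle^{-a-k}$ for $k\le3$, where $a>1/2$ and $\varepsilon$ is small. For such tails, Speck's norm requires $a>5/2$.

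No pointwise decay rate can hold uniformly on a ball of $X$, since all time translates of a small solution have small data. Decay is expressed instead by scattering and by the spacetime bounds below.

The proof does not use the null condition. It applies to systems

$$
\partial_tu+A^j\partial_ju=G(u):=N(u)-M^j(u)\partial_ju,\qquad u:\mathbb R^{1+3}\to\mathbb R^n,\tag{2}
$$

with the following properties.

- **(H1)** The matrices $A^j$ are constant, real and symmetric. The eigenvalues of $A(\xi)=A^j\xi_j$ lie in $\{0,\pm|\xi|\}$.
- **(H2)** $M^j$ and $N$ are smooth, with $M^j=O(|u|^2)$ and $N=O(|u|^3)$. Near $0$ there is a smooth matrix $\Sigma(u)=\mathrm{Id}+O(|u|^2)$ such that $\Sigma$ and $\Sigma(A^j+M^j)$ are symmetric.
- **(H3)** $\Pi_0G(v)=0$ for $v\in H^\infty$, where the Fourier multiplier $\Pi_0$ is the orthogonal projection onto $\ker A(\xi)$.

For (2), put $U(t)=e^{-tA^j\partial_j}$, and replace "divergence-free" by $\Pi_0f=0$ in the definition of $X$.

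The MBI system is of this form, with

$$
A(\xi)(D,B)=(-\xi\times B,\ \xi\times D),\qquad M^j=A^j(h''-\mathrm{Id}),\qquad \Sigma=h'',\qquad N=0 .
$$

Indeed, $h=1+|u|^2/2+O(|u|^4)$, the matrices $h''A^jh''$ are symmetric, and $G(v)=-A^j\partial_j(h'(v)-v)$ is annihilated by $\Pi_0$. The same holds for any nonlinear electrodynamics whose smooth energy density has this expansion.

Call a curve $t\mapsto\gamma(t)\in\mathbb R^3$ *causal* if it is 1-Lipschitz, and set

$$
[f]=\sup_{\gamma\ \rm causal}\Big(\int_0^\infty|(U(t)f)(\gamma(t))|^2\,dt\Big)^{1/2}.
$$

We will show that, for every $f\in X$,

$$
[f]\le C\|f\|_X,\qquad \lim_{T\to\infty}[U(T)f]=0.\tag{3}
$$

**Theorem 2.** Assume (H1)–(H3), and assume that $N=0$ or $\sigma=0$. For every $R>0$ there is $\eta>0$ such that the following holds on
$$\mathcal U_R=\{f\in X:\|f\|_X<R,\ [f]<\eta\}.$$
The constants $C,C_p$ do not depend on $R$.

**(a)** Each $f\in\mathcal U_R$ launches a solution $u\in C([0,\infty);X)$, unique among $C^1$ solutions. It satisfies $\sup_t\|u(t)\|_X\le C\|f\|_X$, and $\|(u,\nabla u)\|_{L^p_tL^\infty_x}\le C_p\|f\|_X$ for all $p>2$.

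**(b)** The map $f\mapsto u$ is continuous from $\mathcal U_R$ to $L^\infty([0,\infty);X)$. Any two of these solutions satisfy $\sup_t\|u(t)-u'(t)\|_{L^2}\le C\|f-f'\|_{L^2}$.

**(c)** There is $f_+\in X$ with $\|u(t)-U(t)f_+\|_X\to0$ as $t\to\infty$. The map $f\mapsto f_+$ is injective.

**(d)** If also $f\in\dot H^r$ for some $r>s$, with norm of any size, then $\sup_t\|u(t)\|_{\dot H^r}<\infty$.

**(e)** Each $f\in\mathcal U_R$ is the scattering state of a solution $u\in C([0,\infty);X)$ with $\sup_t\|u(t)\|_X\le C\|f\|_X$.

Theorem 1 follows from Theorem 2, (3) and time reversal. By (3), the sets $\mathcal U_R$ also contain data of arbitrarily large norm as $R$ grows.

**Corollary 3.** Let $u\in C([0,\infty);H^s)$ be an MBI solution of any size that scatters in $H^s$. Then all divergence-free data sufficiently close to $u(0)$ in $H^s$ launch future-global solutions that scatter in $H^s$. These solutions converge to $u$ in $L^\infty([0,\infty);H^s)$ as the data converge to $u(0)$.

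A variant of the argument allows several propagation speeds, at the cost of an arbitrarily small loss in the uniform bound.

**Theorem 4.** In (H1), allow the eigenvalues $0,\pm c_1|\xi|,\dots,\pm c_l|\xi|$ with $c_a>0$, and assume (H2) and (H3). Let $\bar s>s>5/2$. If $\Pi_0f=0$ and $\|f\|_{H^{\bar s}}$ is small enough, then (2) has a global solution in $C(\mathbb R;H^{\bar s})$. It is bounded by $C\|f\|_{H^{\bar s}}$ in $H^s$ and scatters in $H^s$.

This includes the wave systems

$$
\partial_t^2\phi^a-c_a^2\Delta\phi^a=q^{\alpha\beta}_{ab}(\partial\phi)\,\partial_\alpha\partial_\beta\phi^b+F^a(\partial\phi),
$$

where $q^{\alpha\beta}_{ab}=q^{\beta\alpha}_{ab}=q^{\alpha\beta}_{ba}=O(|\partial\phi|^2)$ and $F=O(|\partial\phi|^3)$. To see this, cut off the coefficients away from $0$, put $c=\operatorname{diag}(c_a)$, and take

$$
u=(\partial_t\phi,\ c\nabla\phi),\qquad \Sigma=\operatorname{diag}\big(\mathrm{Id}-q^{00},\ (\delta^{jk}+c^{-1}q^{jk}c^{-1})_{j,k}\big).
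$$

Only the $\partial_t\phi$ components of $G$ are nonzero, which gives (H3). Thus Theorem 4 answers the question of [8] for nonlinearities that do not depend on $\phi$ itself. When the speeds are equal, Theorem 2 removes the loss.

### Method and notation

Energy travels along curves that are almost causal. The coefficients in the energy identity therefore need to be integrable only along such curves. Section 2 proves the required trace estimate for free waves. Section 3 turns trace bounds into energy bounds. Sections 4–6 close the nonlinear argument, and Section 7 proves Theorem 4.

Frequencies $\lambda,\mu,\Lambda$ are dyadic. The multiplier $P_{\le\lambda}$ has symbol $\varphi(\xi/\lambda)$, where $\varphi$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Put $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$, $P_{>\lambda}=1-P_{\le\lambda}$ and $u_\lambda=P_\lambda u$.

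Since $\|\langle\xi\rangle\hat f\|_{L^1}\lesssim\|f\|_X$, solutions in $C(I;X)$ are $C^1$, with bounded derivatives when $I$ is compact. Constants may depend on $s,\sigma$ and the system, but not on the time interval. We prove estimates on compact intervals. Norms on unbounded intervals are suprema over compact subintervals. The hypotheses of Theorem 2 are in force through Section 6.

## 2. A trace estimate along causal curves

The *excess* of a Lipschitz curve $\gamma:J\to\mathbb R^3$ is $\int_J(|\dot\gamma|-1)_+\,dt$. Trace estimates for curves with speed bounded away from $1$ appear in Chen [7]. We need an estimate that is uniform up to speed $1$.

**Lemma 5.** Let $\hat f$ be supported in $\lambda/2\le|\xi|\le2\lambda$, and let $\gamma:J\to\mathbb R^3$ have excess at most $1/\lambda$. Then

$$
\big\|(e^{\pm it|\nabla|}f)(\gamma(t))\big\|_{L^2(J)}\lesssim\lambda\|f\|_{L^2}.
$$

*Proof.* **Step 1: reduction to causal curves.** Let $\tilde\gamma$ start at the same point as $\gamma$ and have velocity $\dot\gamma/\max(1,|\dot\gamma|)$. It is causal, and $|\gamma-\tilde\gamma|\le1/\lambda$.

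Let $w$ be bounded and continuous, with spatial frequencies in $|\xi|\le2\lambda$. From $w=P_{\le2\lambda}w$ we get

$$
|w(t,\gamma(t))|\lesssim\int\lambda^3\langle\lambda y\rangle^{-4}|w(t,\tilde\gamma(t)-y)|\,dy .
$$

Minkowski's inequality gives

$$
\|w(t,\gamma(t))\|_{L^2(J)}\lesssim\sup_{\gamma'\ \rm causal}\|w(t,\gamma'(t))\|_{L^2(J)}.\tag{4}
$$

So we may assume that $\gamma$ is causal. By scaling and conjugation, we may also assume that $\lambda=1$ and that the sign is $+$.

**Step 2: the kernel.** Choose a real $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and let $Tf(t)=(e^{it|\nabla|}\chi(|\nabla|)f)(\gamma(t))$. Write

$$
\tau=t-t',\qquad r=|\gamma(t)-\gamma(t')|,\qquad d=d(t,t')=|\tau|-r\ge0 .
$$

In polar coordinates, the kernel of $TT^*$ is

$$
K(t,t')=\frac{\psi(\tau-r)-\psi(\tau+r)}{r},\qquad \psi(z)=\frac{i}{4\pi^2}\int e^{iz\rho}\chi(\rho)^2\rho\,d\rho .
$$

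The function $\psi$ is Schwartz, and $K$ is bounded. For $|\tau|>1$,

$$
K=\frac{\psi(d\operatorname{sgn}\tau)}{\tau}+O(\tau^{-2}).
$$

Indeed, if $r\le|\tau|/2$, both $K$ and the main term decay rapidly in $\tau$. If $r>|\tau|/2$, the term whose argument has modulus $|\tau|+r$ decays rapidly. In the other term we use $1/r-1/|\tau|=d/(r|\tau|)$ and the boundedness of $d\,\psi(\pm d)$.

Since $|\psi(\pm d)-\psi(0)\mathbf 1_{d\le1}|\lesssim\min(d,1/d)$, it follows that

$$
K=\psi(0)\frac{\mathbf 1_{d\le1}\mathbf 1_{|\tau|>1}}{\tau}
+O\Big(\sum_{a\in2^{\mathbb Z}}\min(a,a^{-1})\frac{\mathbf 1_{a<d\le2a}}{|\tau|}\Big)+O(\langle\tau\rangle^{-2}).\tag{5}
$$

**Step 3: superadditivity.** The triangle inequality gives

$$
d(t_1,t_3)\ge d(t_1,t_2)+d(t_2,t_3)\qquad(t_1\le t_2\le t_3).
$$

Fix $a>0$. Cut $J$, from left to right, into intervals $J_i$ whose endpoints satisfy $d=a$, except that $d\le a$ for the last one. There are finitely many, because $d\le|\tau|$. Since $d$ is nonnegative and superadditive,

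$$
d\le a\ \text{ on }J_i\times J_i,\qquad d\ge(|i-k|-1)a\ \text{ on }J_i\times J_k .
$$

For $i\ne k$, Hilbert's inequality shows that the kernel $1/|\tau|$ has norm at most $\pi$ from $L^2(J_k)$ to $L^2(J_i)$. The kernel $\mathbf 1_{a<d\le2a}/|\tau|$ is supported on the blocks with $1\le|i-k|\le3$. Its norm on $L^2(J)$ is therefore at most $6\pi$. This controls the sum in (5).

For the first term of (5), use the partition with $a=1$. On the diagonal blocks the kernel is that of the truncated Hilbert transform, which is bounded on $L^2$. The remaining blocks have $1\le|i-k|\le2$ and are handled by Hilbert's inequality. The last term of (5) is integrable in $\tau$. Hence $\|TT^*\|\lesssim1$. ∎

Define

$$
S_\theta=L_t^{2/\theta}L_x^{2/(1-\theta)}\quad(0\le\theta<1),\qquad
\|w\|_{S_1(I)}=\sup_{\operatorname{excess}(\gamma)\le1}\|w(t,\gamma(t))\|_{L^2(I)} .
$$

The norm $S_1$ is used only for continuous functions. It increases with $I$, since a curve can be extended by constants. Its square is subadditive in $I$, and $\|w\|_{S_1(I)}\le|I|^{1/2}\|w\|_{L^\infty}$.

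On $\ker\Pi_0$, the group $U(t)$ is a sum of the two half-wave groups composed with $L^2$ projections. Hence, if $\Pi_0f=0$, Lemma 5 applies to $U(t)f_\lambda$. So does the usual Strichartz estimate

$$
\|U(t)f_\lambda\|_{S_\theta}\lesssim(1-\theta)^{-1/2}\lambda^\theta\|f_\lambda\|_{L^2},\qquad0\le\theta<1.\tag{6}
$$

The dependence on $\theta$ matters only in Section 7. It follows from the standard $TT^*$ proof. At frequency $1$, the dispersive bound between the dual spatial spaces is $C|t|^{-\theta}$. The one-dimensional Hardy–Littlewood–Sobolev constant for this kernel is [11]
$$\pi^{\theta-1/2}\,\Gamma(\tfrac{1-\theta}2)\big/\Gamma(1-\tfrac\theta2)\lesssim(1-\theta)^{-1}.$$

## 3. The linear energy estimate

On $I\times\mathbb R^3$, set

$$
\|v\|_Y=\|v\|_{L^\infty L^2}+\sup_{\|w\|_{S_1}\le1}\|wv\|_{L^2_{t,x}},\qquad
\|F\|_{Y'}=\sup_{\|v\|_Y\le1}\iint|F||v| .
$$

These definitions give

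$$
\|F\|_{Y'}\le\|F\|_{L^1L^2},\qquad \|w_1w_2v\|_{Y'}\le\|w_1\|_{S_1}\|w_2\|_{S_1}\|v\|_Y.\tag{7}
$$

Let $L_u=\partial_t+(A^j+M^j(u))\partial_j$. The next proof is a version of Alinhac's ghost weight method [1], with the weight defined by an optimal control problem.

**Lemma 6.** Let $u\in C(I;X)$ solve (2), with $\kappa_0=\|u\|_{L^\infty}+\|(u,\nabla u)\|_{S_1}$ sufficiently small. For $v\in C(I;H^1)\cap C^1(I;L^2)$ and $t_0\in I$,

$$
\|v\|_Y\lesssim\|v(t_0)\|_{L^2}+\|L_uv\|_{Y'}.
$$

*Proof.* By time reversal and splitting $I$, we may assume $I=[t_0,T]$. Put

$$
e=\langle\Sigma(u)v,v\rangle\approx|v|^2,\qquad \mathbf p^j=\langle\Sigma(u)(A^j+M^j(u))v,v\rangle .
$$

By (H1) and (H2), $|\mathbf p|\le ce$, where $c=1+C_0|u|^2$. By (H2) and the bound $|\partial_tu|\lesssim|\nabla u|+|u|^3$,

$$
\partial_te+\operatorname{div}\mathbf p=\mathcal R,\qquad
|\mathcal R|\lesssim|v||L_uv|+|(u,\nabla u)|^2|v|^2.\tag{8}
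$$

Every curve with $|\dot\gamma|\le c(t,\gamma)$ has excess at most $1/2$. Indeed, as long as its accumulated excess is at most $1$, that excess is bounded by $C_0\|u\|_{S_1}^2\le1/2$. The claim follows by continuity.

Let $V\ge0$ be bounded and Lipschitz, with $\|V^{1/2}\|_{S_1}\le1$. For a measurable control $a:I\to\{|y|\le1\}$, let $\gamma_{t,x,a}$ solve
$$\dot\gamma(t')=c(t',\gamma(t'))\,a(t'),\qquad\gamma(t)=x.$$
Define

$$
W(t,x)=\sup_a\int_t^TV(t',\gamma_{t,x,a}(t'))\,dt' .
$$

The excess bound gives $0\le W\le1$. Since $c$ and $V$ are bounded and Lipschitz, Gronwall's inequality shows that these integrals are Lipschitz in $(t,x)$, uniformly in $a$. So $W$ is Lipschitz.

Using a constant control $a$ on $[t,t+\epsilon]$, and an arbitrary control afterwards, gives

$$
W(t,x)\ge\int_t^{t+\epsilon}V(t',\gamma_{t,x,a}(t'))\,dt'+W(t+\epsilon,\gamma_{t,x,a}(t+\epsilon)).
$$

At a point where $W$ is differentiable, let $\epsilon\to0$ and maximize over $a$. This yields

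$$
\partial_tW+c|\nabla W|+V\le0\quad\text{a.e.}
$$

Consequently $\partial_t(We)+\operatorname{div}(W\mathbf p)\le-Ve+|\mathcal R|$. Since $e,\mathbf p\in W^{1,1}(I\times\mathbb R^3)$, we may integrate to obtain

$$
\iint Ve\le\int e(t_0)\,dx+\iint|\mathcal R| .
$$

If $\|w\|_{S_1}\le1$, the continuous function $|w|^2$ is an increasing limit of such functions $V$. So the same bound holds for $V=|w|^2$. Together with the integral of (8), this gives

$$
\|v\|_Y^2\lesssim\|v(t_0)\|_{L^2}^2+\|\mathcal R\|_{L^1_{t,x}}<\infty .
$$

Finally, $\|\mathcal R\|_{L^1}\lesssim\|v\|_Y\|L_uv\|_{Y'}+\kappa_0^2\|v\|_Y^2$ by (7), and the last term is absorbed. ∎

## 4. Dispersive bounds with a source term

Fix $0<\delta<\min\{1/4,\ 1-\sigma,\ (s-5/2)/2\}$. For $w\in C(I;X)$ and $g=(\partial_t+A^j\partial_j)w$, define

$$
\|w\|_Z=\|w\|_{L^\infty X}+\|g\|_{L^1L^2}+\sup_{\lambda\ge1}\lambda^{s-1-4\delta}\|g_\lambda\|_{L^1L^2},
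$$

$$
\|w\|_{\mathcal D}=\|w\|_{L^\infty_{t,x}}+\|(w,\nabla w)\|_{S_1}+\|(w,\nabla w)\|_{S_{1-\delta}} .
$$

The norm $Z$ allows the source to lose slightly more than one derivative. We recover half of this loss by a frequency-dependent subdivision of time, an idea of Bahouri–Chemin [4] and Tataru [16].

**Lemma 7.**

**(i)** For $0\le\theta\le1$,

$$
\|w_\lambda\|_{S_\theta}\le C_\theta\|w\|_Z\cdot\begin{cases}\lambda^{\theta-\sigma},&\lambda\le1,\\ \lambda^{\theta(3/2+2\delta)-s},&\lambda\ge1,\end{cases}\tag{9}
$$

where $C_\theta\lesssim(1-\theta)^{-1/2}$ for $\theta<1$, and $C_1<\infty$. Consequently

$$
\|w\|_{\mathcal D}+\|\nabla w\|_{S_{2\delta}}+\sup_\lambda\lambda^{s-4\delta}\|w_\lambda\|_{S_{2\delta}}\lesssim\|w\|_Z,\tag{10}
$$

and $\|(w,\nabla w)\|_{L^pL^\infty}\lesssim_p\|w\|_Z$ for $p>2$. If $\sigma=0$, then also $\|w\|_{S_{2\delta}}\lesssim\|w\|_Z$.

**(ii)** Uniformly in $I$ and in $\|w\|_Z\le R$, we have $\|w\|_{\mathcal D}\to0$ as $\|w\|_{L^\infty L^2}\to0$.

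**(iii)** Uniformly in $\|f\|_X\le R$, we have $\|U(t)f\|_{\mathcal D([0,\infty))}\to0$ as $[f]\to0$.

*Proof.* Suppose that $\|w_\lambda\|_{L^\infty L^2}\le a$ and $\|g_\lambda\|_{L^1L^2}\le ma$, where $m\ge\max(1,\lambda)$. Cut $I$ into $O(m)$ intervals on each of which $\|g_\lambda\|_{L^1L^2}\le a$. When $\theta=1$, first fix a curve of excess at most $1$, and arrange also that its excess is at most $1/\lambda$ on each piece.

On each piece, Duhamel's formula and Minkowski's inequality, with (6) or Lemma 5, give the bound $C_\theta\lambda^\theta a$. Summing in $\ell^{2/\theta}$, we obtain

$$
\|w_\lambda\|_{S_\theta}\lesssim C_\theta\lambda^\theta m^{\theta/2}a.\tag{11}
$$

(i) For $\lambda\le1$, take $a=C\lambda^{-\sigma}\|w\|_Z$ and $m=1$. For $\lambda\ge1$, take $a=C\lambda^{-s}\|w\|_Z$ and $m=\lambda^{1+4\delta}$. This proves (9).

The other bounds follow from (9) by dyadic summation and Bernstein's inequality, using

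$$
1-\delta>\sigma,\qquad 5/2+2\delta<s,\qquad 3\delta+4\delta^2\le4\delta .
$$

The same computation gives $\|w_\lambda\|_{\mathcal D}\lesssim\min(\lambda,\lambda^{-1})^{c}\|w\|_Z$ for some $c>0$. It therefore suffices to prove (ii) and (iii) for each fixed $\lambda$.

(ii) Apply (11) with $a=C\|w\|_{L^\infty L^2}$ and $m=1+\lambda+CR/a$. Then $m^{\theta/2}a\to0$ as $a\to0$. Bernstein's inequality handles the $L^\infty$ norm.

(iii) Let $v=U(t)f$. Subdivision and (4) give $\|v_\lambda\|_{S_1}\lesssim(1+\lambda)^{1/2}[f]$. Since $S_{1/2}=L^4_{t,x}$, Lemma 6 with $u=0$ gives

$$
\|v_\lambda\|_{S_{1/2}}^2\le\|v_\lambda\|_{S_1}\|v_\lambda\|_Y\lesssim_\lambda R[f].
$$

Interpolating with the bound (9) in $S_{1-\delta/2}$ shows that $\|v_\lambda\|_{S_{1-\delta}}\to0$. The same conclusions hold for $\nabla v_\lambda$, which is the convolution of $v_\lambda$ with an integrable kernel. Finally, $|\partial_tv_\lambda|\lesssim R$, so testing on constant curves gives $\|v_\lambda\|_{L^\infty}^3\lesssim R\|v_\lambda\|_{S_1}^2$. ∎

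Since $\|U(t)f\|_Z=\|f\|_X$, the first part of (3) follows from (10). The second part holds when $\hat f\in C_c^\infty(\mathbb R^3\setminus0)$, because then $\|U(t)f\|_{L^\infty}=O(1/t)$. It extends to $X$ by density.

## 5. Nonlinear estimates

Consider the following triples of spacetime norms:

$$
(\mathcal A,\mathcal B,\mathcal C)=(S_1,Y,Y'),\qquad(L^\infty_{t,x},L^2_{t,x},L^2_{t,x}),\qquad(S_{1-\nu},S_{2\nu},L^1L^2)\quad(0<\nu<1/4).
$$

Each norm is monotone in the absolute value, is invariant under spatial translations, and satisfies Minkowski's integral inequality. In particular, spatial convolution with a finite measure is bounded in each norm by the total variation of the measure. Each triple satisfies

$$
\|w_1w_2v\|_{\mathcal C}\le\|w_1\|_{\mathcal A}\|w_2\|_{\mathcal A}\|v\|_{\mathcal B}.\tag{12}
$$

**Lemma 8.** Let $u\in C(I;X)$ solve (2), with $|u|\le1$, and let $K\ge1$ be an integer. For each triple above,

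$$
\|L_uu_\lambda\|_{\mathcal C}\le C_K\,\alpha^2\beta_\lambda,
$$

where

$$
\alpha=\|(u,\nabla u)\|_{\mathcal A},\qquad\beta_\lambda=\sum_\mu\min\{1,(\mu/\lambda)^K\}\|u_\mu\|_{\mathcal B}.
$$

The constant does not depend on the triple.

*Proof.* We have

$$
L_uu_\lambda=P_\lambda N(u)-[P_\lambda,M^j(u)]\partial_ju .
$$

For $\Phi=M^j$ or $\Phi=N$, use Meyer's telescoping formula

$$
\Phi(u)=\sum_\mu\Phi_\mu u_\mu,\qquad \Phi_\mu=\int_0^1\Phi'(P_{\le\mu/2}u+\tau u_\mu)\,d\tau .
$$

For each $t$ the series converges uniformly in $x$, since $\hat u(t)\in L^1$. Put

$$
b_\mu=\sum_{k=0}^K\mu^{-k}|\nabla^ku_\mu|,\qquad a_\mu=b_\mu+\sum_{k=0}^K\mu^{-k}|\nabla^kP_{\le\mu/2}u| .
$$

Then $\|a_\mu\|_{L^\infty}\lesssim1$, $\|a_\mu\|_{\mathcal A}\lesssim\alpha$ and $\|b_\mu\|_{\mathcal B}\lesssim\|u_\mu\|_{\mathcal B}$. By (H2) and the chain rule, for $k\le K$,

$$
|\nabla^k(M^j_\mu u_\mu)|\lesssim\mu^ka_\mu b_\mu,\qquad|\nabla^k(N_\mu u_\mu)|\lesssim\mu^ka_\mu^2b_\mu .
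$$

Each of the operators $P_\lambda$ and $P_{>\lambda/8}$ is convolution with a measure of total variation $O(1)$. Each can also be written as $\lambda^{-K}\sum_{|\iota|=K}k_\iota*\partial^\iota$, with $\|k_\iota\|_{L^1}\lesssim1$. Use the first form when $\mu\ge\lambda$ and the second when $\mu<\lambda$. By (12),

$$
\|P_\lambda N(u)\|_{\mathcal C}\lesssim\alpha^2\beta_\lambda,\qquad
\|w\,P_{>\lambda/8}M^j(u)\|_{\mathcal C}\lesssim\|w\|_{\mathcal A}\,\alpha\beta_\lambda .
$$

The second estimate, with $w=|\nabla u|$ and $w=|\nabla u_\lambda|$, bounds both terms of $[P_\lambda,P_{>\lambda/8}M^j(u)]\partial_ju$.

It remains to treat $m=P_{\le\lambda/8}M^j(u)$. By frequency support, in $[P_\lambda,m]\partial_ju$ we may replace $u$ by $\tilde u=\sum_{\lambda/4\le\mu\le4\lambda}u_\mu$. If $k_\lambda$ is the kernel of $P_\lambda$, then

$$
|[P_\lambda,m]\partial_j\tilde u(x)|\le\int_0^1\!\!\int|y||k_\lambda(y)|\,|\nabla m(x-\tau y)|\,|\nabla\tilde u(x-y)|\,dy\,d\tau .
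$$

The function $|\nabla m|$ is bounded by the convolution of $|u||\nabla u|$ with a kernel of mass $O(1)$. So (12) bounds this term by $C\lambda^{-1}\alpha^2\|\nabla\tilde u\|_{\mathcal B}\lesssim\alpha^2\beta_\lambda$. ∎

We record three bounds for the source. If $|w|,|w'|\le1$, then (H2), Lemma 7(i) and (12) with $\nu=\delta$ give

$$
\|G(w)\|_{L^1L^2}\lesssim\|w\|_{S_{1-\delta}}^2\|w\|_Z,\tag{13}
$$

$$
\|G(w)-G(w')\|_{L^1L^2}\lesssim(\|w\|_Z+\|w'\|_Z)^2\|w-w'\|_Z.\tag{14}
$$

In the quasilinear terms, the differentiated factor is placed in $S_{2\delta}$. In the terms coming from $N$, an undifferentiated factor is placed there, which is allowed because then $\sigma=0$.

For a solution $u$ with $|u|\le1$, write $P_\lambda G(u)=L_uu_\lambda-M^j(u)\partial_ju_\lambda$. Use the same triple, with $K>s$. By (10), $\beta_\lambda\lesssim\lambda^{4\delta-s}\|u\|_Z$. Lemma 8 and (12) then give

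$$
\sup_{\lambda\ge1}\lambda^{s-1-4\delta}\|P_\lambda G(u)\|_{L^1L^2}\lesssim\|(u,\nabla u)\|_{S_{1-\delta}}^2\|u\|_Z.\tag{15}
$$

To control high-frequency tails, as in the frequency envelope method, define for $r>s$ and $\Lambda\ge1$

$$
\|f\|_{r,\Lambda}^2=\sum_\lambda\omega(\lambda)^2\|f_\lambda\|_{L^2}^2,\qquad\omega(\lambda)=\lambda^s\min\{1,(\lambda/\Lambda)^{r-s}\}.
$$

These norms are invariant under $U(t)$. They tend to $0$ as $\Lambda\to\infty$, uniformly on compact subsets of $X$. Moreover,

$$
\|f\|_X\lesssim\Lambda^s\|f\|_{L^2}+\|f\|_{s+1,\Lambda}.\tag{16}
$$

**Proposition 9.** There is $\kappa>0$ with the following properties. Let $u\in C(I;X)$ solve (2), with $\|u\|_{\mathcal D}\le\kappa$, and let $t_0\in I$.

**(A)** For $r=s+1$ and all $\Lambda\ge1$,
$$\sup_t\|u(t)\|_{r,\Lambda}\lesssim\|u(t_0)\|_{r,\Lambda}.$$
The same holds for any $r>s$, provided $\|(u,\nabla u)\|_{S_1}\le\kappa_r$ for a suitable $\kappa_r>0$.

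**(B)** $\|u\|_Z\lesssim\|u(t_0)\|_X$.

**(C)** Let $v\in C(I;X)$, with $\partial_tv\in C(I;L^2)$ and $\|v\|_{\mathcal D}\le\kappa$. Put $\mathcal E=(\partial_t+A^j\partial_j)v-G(v)$. Then

$$
\|u-v\|_{L^\infty L^2}\lesssim\|u(t_0)-v(t_0)\|_{L^2}+\|\mathcal E\|_{L^1L^2}.
$$

*Proof.* We may assume that $I$ is compact.

(A) Take $K>r$. Then

$$
\frac{\omega(\lambda)}{\omega(\mu)}\min\{1,(\mu/\lambda)^K\}\le\min\{(\lambda/\mu)^s,(\mu/\lambda)^{K-r}\}.
$$

Lemma 8 and Schur's test give

$$
\big\|\omega(\lambda)\|L_uu_\lambda\|_{\mathcal C}\big\|_{\ell^2}\le C_r\alpha^2\big\|\omega(\lambda)\|u_\lambda\|_{\mathcal B}\big\|_{\ell^2}.
$$

Let $y=\|\omega(\lambda)\|u_\lambda\|_Y\|_{\ell^2}$. For the triple $(L^\infty,L^2,L^2)$ the right side is finite, because $\omega(\lambda)\le\lambda^s$. By Lemma 6 and (7), it follows that $y<\infty$. Lemma 6 and the triple $(S_1,Y,Y')$ now give

$$
y\le C\|u(t_0)\|_{r,\Lambda}+C_r\|(u,\nabla u)\|_{S_1}^2\,y .
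$$

The last term is absorbed.

(B) The norm $\|u\|_Z$ is finite. Indeed, $G(u)\in C(I;L^2)$, and Lemma 8 with $(L^\infty,L^2,L^2)$ gives $\|P_\lambda G(u)\|_{L^1L^2}=O(\lambda^{1-s})$ for $\lambda\ge1$.

Estimate $P_{\le1}u$ in $X$ by Duhamel's formula, and $P_{>1}u$ by (A) with $\Lambda=1$. With (13) and (15), this gives $\|u\|_Z\lesssim\|u(t_0)\|_X+\kappa^2\|u\|_Z$.

(C) Let $z=u-v$. We may assume $z(t_0)\in L^2$. Then $z\in C(I;H^1)\cap C^1(I;L^2)$, and

$$
L_uz=N(u)-N(v)-(M^j(u)-M^j(v))\partial_jv-\mathcal E .
$$

Hence $|L_uz|\lesssim(|u|+|v|+|\nabla v|)^2|z|+|\mathcal E|$. By (7), $\|L_uz\|_{Y'}\lesssim\kappa^2\|z\|_Y+\|\mathcal E\|_{L^1L^2}$. Apply Lemma 6 and absorb the first term. ∎

## 6. Proofs of Theorem 2 and Corollary 3

We use the classical local theory of symmetrizable hyperbolic systems ([9]; [5, Ch. 10]). Data in $H^m$, $m>5/2$, that are small in $L^\infty$ launch a unique local solution in $C_tH^m$. It continues as long as $\|u\|_{L^\infty}$ stays small and $\|\nabla u\|_{L^\infty}$ stays bounded. By (H3), the constraint $\Pi_0u=0$ is preserved.

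For every $f\in\mathcal U_R$ and $t_0\ge0$, we will construct a solution on $[0,\infty)$ with

$$
u(t_0)=U(t_0)f,\qquad\|u\|_{\mathcal D([0,\infty))}\le\kappa/2.\tag{17}
$$

Parts (a)–(d) use only $t_0=0$. Write $v=U(t)f$.

**Step 1: smooth data.** Let $f\in\mathcal U_R\cap H^\infty$. By Lemma 7(iii), we can make $\|v\|_{\mathcal D}$ as small as we wish by decreasing $\eta$.

Let $I\subset[0,\infty)$ be a compact interval containing $t_0$ on which the local solution exists and $\|u\|_{\mathcal D(I)}\le\kappa$. Proposition 9(B), (C) and (13) give

$$
\|u-v\|_{Z(I)}\lesssim R,\qquad\|u-v\|_{L^\infty(I;L^2)}\lesssim\|G(v)\|_{L^1L^2}\lesssim R\|v\|_{\mathcal D}^2 .
$$

By Lemma 7(ii), we can choose $\eta=\eta(R)$ so that

$$
\|u\|_{\mathcal D(I)}\le\|v\|_{\mathcal D}+\|u-v\|_{\mathcal D(I)}\le\kappa/2 .
$$

The norm $\|u\|_{\mathcal D(I)}$ depends continuously on the endpoints of $I$. For $I=\{t_0\}$ it equals $\|v(t_0)\|_{L^\infty}\le\kappa/2$. So the bound holds throughout the interval of existence in $[0,\infty)$. By (B), $\nabla u$ stays bounded. Hence the solution exists on $[0,\infty)$ and satisfies (17).

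**Step 2: general data, and parts (a) and (b).** Let $u,u'$ satisfy (17) for $f,f'\in\mathcal U_R$, with $\|f-f'\|_X$ small. By (10), the function $w=u'+U(t)(f-f')$ satisfies $\|w\|_{\mathcal D}\le\kappa$. Its error in (C) is $G(u')-G(w)$, and $w(t_0)=u(t_0)$. So (B), (C) and (14) give

$$
\|u-w\|_{L^\infty L^2}\lesssim R^2\|f-f'\|_X .
$$

Applying (16) to $u-w$ and using (A), we get, for every $\Lambda\ge1$,

$$
\|u-u'\|_{L^\infty X}\lesssim(1+R^2)\Lambda^s\|f-f'\|_X+\|f\|_{s+1,\Lambda}+\|f'\|_{s+1,\Lambda}.\tag{18}
$$

The set $\mathcal U_R$ is open by (3), and $H^\infty$ data are dense in it. If smooth data converge to $f\in\mathcal U_R$, then (18) shows that their solutions are Cauchy in $L^\infty([0,\infty);X)$. The limit is a solution, is continuous in $X$, and satisfies (17) by Fatou's lemma.

The bounds in (a) follow from (B) and Lemma 7(i). Part (b) follows from (18) and (C).

For uniqueness, let $u'$ be any $C^1$ solution with the same data, and put $z=u-u'$. On each compact set, $|L_uz|\le C|z|$. The energy density and flux of $z$ satisfy $|\mathbf p|\le2e$. Integrate (8) over truncated backward cones of speed $2$ and apply Gronwall's inequality. This gives $z=0$.

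**Step 3: part (c).** By (B), $G(u)\in L^1([0,\infty);L^2)$. Therefore

$$
U(-t)u(t)-f=\int_0^tU(-t')G(u(t'))\,dt'
$$

converges in $L^2$ as $t\to\infty$. By (A) and (16), it converges in $X$. This defines $f_+$, and $u(t)-U(t)f_+\to0$ in both $X$ and $L^2$.

If $f_+=f'_+$, then $\|u(t)-u'(t)\|_{L^2}\to0$. Applying (C) with initial time $t$, and letting $t\to\infty$, gives $f=f'$.

**Step 4: part (d).** As $T\to\infty$, we have $\|U(t)f_+\|_{\mathcal D([T,\infty))}\to0$ by (3) and Lemma 7(iii). Also $\|u-U(t)f_+\|_{\mathcal D([T,\infty))}\to0$ by Step 3 and Lemma 7(ii). On a bounded interval $J$, we have $\|(u,\nabla u)\|_{S_1(J)}\lesssim R|J|^{1/2}$.

Thus $[0,\infty)$ splits into finitely many intervals on which $\|(u,\nabla u)\|_{S_1}\le\kappa_r$. Apply (A) on each of them, multiply by $\Lambda^{r-s}$, and let $\Lambda\to\infty$. This bounds $u$ in $L^\infty\dot H^r$.

**Step 5: part (e).** Let $u^\tau$ be the solution (17) with $t_0=\tau$. Put $\rho(t)=\|G(v)\|_{L^1([t,\infty);L^2)}$, which tends to $0$ by (13). By (C) on $[t,\tau]$,

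$$
\|u^\tau(t)-v(t)\|_{L^2}\lesssim\rho(t)\qquad(t\le\tau).
$$

A second application of (C) gives $\|u^{\tau'}-u^\tau\|_{L^\infty L^2}\lesssim\rho(\tau)$ for $\tau'\ge\tau$. By (A), $\|u^\tau(t)\|_{s+1,\Lambda}\lesssim\|f\|_{s+1,\Lambda}$ uniformly in $t$ and $\tau$.

By (16), $u^\tau$ therefore converges in $L^\infty X$ as $\tau\to\infty$. The limit $u$ is a solution. It satisfies $\|u\|_{L^\infty X}\lesssim\|f\|_X$, the same tail bound, and $\|u(t)-v(t)\|_{L^2}\lesssim\rho(t)$. One more use of (16) gives $\|u(t)-v(t)\|_X\to0$. This proves Theorem 2. ∎

**Proof of Corollary 3.** Take $\sigma=0$ and $R>\|f_+\|_X$, where $f_+$ is the scattering state of $u$. By (3),

$$
[u(T)]\le[U(T)f_+]+C\|u(T)-U(T)f_+\|_X\to0 .
$$

So $u(T)$ lies in the open set $\mathcal U_R$ for some large $T$.

Brenier [6] showed that, in the variables $h^{-1}(1,D\times B,D,B)$, the MBI system is the restriction of a symmetric hyperbolic system to a set of constraints preserved by the flow. This holds for fields of any size. By Kato's theorem [9], data near $u(0)$ in $H^s$ therefore launch solutions on $[0,T]$ that depend continuously on the data in $C([0,T];H^s)$. Now apply Theorem 2(a)–(c) from time $T$. ∎

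## 7. Proof of Theorem 4

With several speeds, Lemma 6 is not available. We use instead an estimate with a small loss of regularity, in the spirit of Yudovich's argument and of [3].

Take $\sigma=0$, so that $X$ carries the $H^s$ norm. The estimates (6) and (9) for $\theta<1$ remain valid. So do (8), Lemma 8 for the Lebesgue triples, (13) and (15). None of their proofs uses equality of the speeds. Constants may now depend on $\bar s$.

Let $u\in C([0,T];H^{\bar s})$ be the local solution. Put $\varepsilon=\|f\|_{H^{\bar s}}$ and $b=\|u\|_{Z([0,T])}$. Since $G(u)\in C_tH^{s-1}$, the quantity $b$ is finite and continuous in $T$. At $T=0$ it is $O(\varepsilon)$. Assume, for a continuity argument, that $b$ is small.

Fix an integer $K>\bar s+1$. Let $\Lambda$ be so large that $\nu=1/\log\Lambda\le\delta$. For $J=[t_0,t_1]\subset[0,T]$, define

$$
\alpha(J)=\|(u,\nabla u)\|_{S_{1-\nu}(J)},\qquad
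E(J)=b\Lambda^{-\bar s}+\sum_\lambda\zeta(\lambda)\|u_\lambda\|_{L^\infty(J;L^2)},
$$

where $\zeta(\lambda)=\min\{\lambda/\Lambda,(\lambda/\Lambda)^{K-1}\}$. Then $E(J)<\infty$ and $E(\{0\})\lesssim(\varepsilon+b)\Lambda^{-\bar s}$. All constants below are independent of $\Lambda$.

Integrating (8) for $u_\lambda$ gives, on $J$,

$$
\|u_\lambda\|_{L^\infty L^2}\lesssim\|u_\lambda(t_0)\|_{L^2}+\|L_uu_\lambda\|_{L^1L^2}+\big\||(u,\nabla u)|^2u_\lambda\big\|_{L^1L^2}.
$$

Apply Lemma 8 and (12) with the triple $(S_{1-\nu},S_{2\nu},L^1L^2)$. Since $\sum_\lambda\zeta(\lambda)\min\{1,(\mu/\lambda)^K\}\lesssim\zeta(\mu)$, we obtain

$$
E(J)\le CE(\{t_0\})+C\alpha(J)^2\sum_\lambda\zeta(\lambda)\|u_\lambda\|_{S_{2\nu}(J)}.
$$

By (9) and $\zeta(\lambda)\le\lambda$,
$$\sum_\lambda\zeta(\lambda)\|u_\lambda\|_{S_{1/2}}\lesssim b\le\Lambda^{\bar s}E(J).$$
Interpolating between $S_0$ and $S_{1/2}$, and using $\Lambda^\nu=\exp(1)$, we get

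$$
\sum_\lambda\zeta(\lambda)\|u_\lambda\|_{S_{2\nu}(J)}\lesssim E(J)^{1-4\nu}\big(\Lambda^{\bar s}E(J)\big)^{4\nu}\lesssim E(J).
$$

Thus $E(J)\le CE(\{t_0\})$ whenever $\alpha(J)$ is below a fixed constant.

By (9), $\alpha([0,T])\lesssim\nu^{-1/2}b$. The quantity $\alpha(J)^{2/(1-\nu)}$ is additive in $J$. So $[0,T]$ splits into at most

$$
1+(C\nu^{-1/2}b)^{2/(1-\nu)}\le1+Cb^2\log\Lambda
$$

intervals on which $\alpha$ is below that constant. Iterating over them gives

$$
\|u_\Lambda\|_{L^\infty L^2}\le E([0,T])\lesssim(\varepsilon+b)\Lambda^{-\bar s+Cb^2}\le(\varepsilon+b)\Lambda^{-(s+\bar s)/2},\tag{19}
$$

provided $b$ is small enough.

Use (19) for frequencies above a large $\Lambda_0$, and Duhamel's formula below $\Lambda_0$. Together with (13) and (15), this yields

$$
b\le C\varepsilon+C\Lambda_0^s\,b^3+C\Lambda_0^{-(\bar s-s)/2}(\varepsilon+b).
$$

Fix $\Lambda_0$ so that the last coefficient is at most $1/2$. Then $b\lesssim\varepsilon+b^3$. For small $\varepsilon$, continuity gives $b\lesssim\varepsilon$ uniformly in $T$. Since $s>5/2$, the continuation criterion makes the $H^{\bar s}$ solution global.

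Finally, $G(u)\in L^1L^2$ gives scattering in $L^2$, and (19) upgrades it to $H^s$. Negative times are treated by time reversal. ∎
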